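\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym,theorem}
\theoremstyle{change}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
{\theorembodyfont{\rmfamily}\newtheorem{Num}[Thm]{}}
\newcommand{\qed}{\ \hglue 0pt plus 1filll $\Box$}
\newenvironment{proof}[1][Proof]{\par\medskip\noindent\emph{#1. }}{\qed\par\medskip}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cH}{\check H}

\begin{document}

\title{\bf A finiteness theorem for the dimension of\\ compact projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the point space of a compact connected topological projective
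plane either has covering dimension $2$, $4$, $8$ or $16$, or is weakly
contractible. The second alternative would contradict a fixed point theorem
published by Cauty, on which our proof does not depend.
\end{abstract}

A projective plane is \emph{topological} if its sets of points and of lines
carry Hausdorff topologies for which joining and intersecting are continuous
\cite{CPP}. The planes over $\RR$, $\CC$, $\HH$ and $\OO$ are compact and
connected, and there is a continuum of further examples. An old problem asks
whether the point space $P$ of every compact connected plane is homeomorphic to
one of the four classical ones. Kramer \cite{K2} divides it into three steps:
\begin{enumerate}
\item[(1)] show that the covering dimension $\dim P$ is finite;
\item[(2)] show that a point space of finite dimension is a manifold;
\item[(3)] identify this manifold.
\end{enumerate}
For smooth planes only the last step arises. It was carried out by Kramer
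\cite{K1} up to homeomorphism, and by McKay \cite{McKay} and Kramer--Stolz
\cite{KS} up to diffeomorphism. This paper is about the first step, for
arbitrary planes.

Almost everything known about the topology of compact connected planes has
finite dimension as a hypothesis. Under this hypothesis L\"owen \cite{Lo},
\cite[54.11]{CPP} settled a conjecture of Freudenthal \cite{Fr}: the dimension
of $P$ is $2m$ with $m=1,2,4$ or $8$, the lines are homotopy equivalent to
$S^m$, and $P$ is an absolute neighborhood retract (ANR) and a homology
manifold with the homology of the classical plane of the same dimension. For
planes over fields, and more generally for planes with large automorphism
groups, the hypothesis can be deduced from the structure theory of locally
compact groups. A general plane has no automorphisms, and its coordinate ring
satisfies no associative or distributive law.

Homological information does not normally bound the covering dimension. By the
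work of Dranishnikov \cite{Dr} and Dydak--Walsh \cite{DW} there are cell-like
images of spheres which have infinite dimension. These spaces are locally
$k$-connected for all $k$, and they have the weak homotopy type, the local
homology and the cohomological dimension of a sphere. Our main result says that
for a projective plane, a single nonzero homotopy group is enough.

\smallskip\noindent\textbf{Theorem A}
{\em Let $P$ be the point space of a compact connected projective plane. If $P$
is not weakly contractible, then $P$ has finite covering dimension, and hence
$\dim P=2,4,8$ or $16$.}
\smallskip

We call a space \emph{acyclic} if its reduced integral singular homology
vanishes.

\smallskip\noindent\textbf{Corollary B}
{\em For the point space $P$ of a compact connected projective plane the
following are equivalent:
{\rm(a)} $\dim P$ is finite;
{\rm(b)} $P$ has finite cohomological dimension with respect to some nonzero
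abelian group;
{\rm(c)} $P$ is an ANR;
{\rm(d)} $P$ is not acyclic.}
\smallskip

One symmetry of finite order can now take the place of a large group. Recall
that a \emph{homology} of a plane is a central collineation whose center is not
on its axis.

\smallskip\noindent\textbf{Corollary C}
{\em A compact connected projective plane has finite dimension if it admits a
nontrivial homology of finite order (for example a reflection), or a continuous
polarity without absolute points, or a coordinate ternary field whose addition
is commutative and satisfies $x+x\ne0$ for $x\neq0$.}
\smallskip

What remains of step (1) is a fixed point problem. A space $X$ is \emph{locally
equiconnected} if any two sufficiently close points are joined by a path which
depends continuously on them and is constant when they coincide. Consider the
following statement.
\begin{enumerate}
\item[(F)] Every self-map of an acyclic, compact, metrizable, locally
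equiconnected space has a fixed point.
\end{enumerate}

\noindent\textbf{Corollary D}
{\em Assume {\rm(F)}. Then every compact connected projective plane has
dimension $2,4,8$ or $16$. More generally, every compact connected generalized
$n$-gon with $n\ge3$ has finite dimension, and $n=3,4$ or $6$.}
\smallskip

Statement (F) is a special case of the Lefschetz--Hopf theorem for locally
equiconnected spaces published by Cauty \cite{Ca1}, \cite{Ca2}. Together with
that theorem, Theorem A therefore completes step (1). We list (F) as a
hypothesis because we have not been able to verify Cauty's proof, and we have
doubts about his underlying theorem on algebraic ANRs in the generality in
which it is stated. Theorem A and Corollaries B and C do not use (F). Without
it we cannot exclude a weakly contractible plane, and we do not address steps
(2) and (3).

\medskip\textbf{Outline of the paper.}
In Section 1 we isolate the properties of a line $L$ that we need, and show that
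$L$ is acyclic or has the homology of a sphere $S^m$. In the second case,
suppose that some suspension of $L$ maps to a sphere with degree one. In
Section 2 we deduce, by a Pontryagin--Thom construction, that compact subsets of
an affine line have no essential maps to certain iterated loop spaces. In
Section 3 we pass from loop spaces to spheres by means of the fibrations of
James and Toda; this bounds the dimension (Corollary \ref{cor:dim}). In
Section 4 we construct the map of degree one. The main point is that the
translations of the line and a $\ZZ/p$-equivariant power construction allow us
to remove a factor $p$ from the degree of a stable map. Section 5 treats acyclic
lines and contains the proofs of the corollaries.

\section{Lines and their homology}

\begin{Num}\label{conv}{\bf Conventions.}
All maps are continuous. For a locally compact space $X$ we write $X^+$ for the
one-point compactification, with base point $\infty$. Thus $S^n=(\RR^n)^+$ and
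$(X\times Y)^+=X^+\wedge Y^+$. Homology is singular homology. We write $\cH^*$
for reduced \v Cech cohomology and put $H^*_c(X)=\cH^*(X^+)$. For locally
contractible metrizable spaces, \v Cech and singular cohomology are naturally
isomorphic \cite[Ch.~6, \S9]{Sp}.

A map from a compact space $A$ to a space of the homotopy type of a CW complex
is homotopic to one which factors through a finite complex, and similarly for
based maps. Finite complexes are ANRs, so the latter map extends over a
neighborhood of $A$ in any metrizable space containing $A$. Loop spaces of CW
complexes, and homotopy fibers of maps between them, have the homotopy type of
CW complexes \cite{Mi}.
\end{Num}

\begin{Num}\label{def}
A \emph{scaled loop} is a locally compact, second countable Hausdorff space $K$
with a point $0$ and two maps
\[
K\times K\to K,\quad(x,a)\mapsto x+a,\qquad\qquad
[0,1]\times K\to K,\quad(t,x)\mapsto t\cdot x,
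\]
which satisfy the following conditions.
\begin{enumerate}
\item[(A)] We have $x+0=0+x=x$, and $(x,a)\mapsto(x,x+a)$ is a homeomorphism of
$K\times K$.
\item[(S)] We have $1\cdot x=x$ and $0\cdot x=t\cdot0=0$, and
$(t,x)\mapsto(t,t\cdot x)$ is a homeomorphism of $(0,1]\times K$.
\end{enumerate}
No other identities are required. We define $y-x$ by $x+(y-x)=y$. Thus
$y-0=y$, and $y-x=0$ if and only if $x=y$. A scaled loop is contractible. The
space $\RR^k$ is a scaled loop, and so is a finite product of scaled loops.

An \emph{abstract line} is a compact connected metrizable space $L$ with two
points $0\ne\infty$, such that $K=L\setminus\{\infty\}$ is a scaled loop with
neutral element $0$, and such that some homeomorphism of $L$ exchanges $0$ and
$\infty$. Then $L=K^+$, and $L$ is the union of the two contractible open sets
$K$ and $L\setminus0$.
\end{Num}

\begin{Num}\label{examples}{\bf Planes and polygons.}
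Every line $L$ of a compact connected projective plane is an abstract line.
Indeed, by \cite[\S\S41--43]{CPP} the plane is metrizable, and
$K=L\setminus\{\infty\}$ is an arcwise connected topological ternary field. Its
addition satisfies (A). If $\gamma$ is an arc from $0$ to $1$ in $K$, then
$t\cdot x=\gamma(t)x$ satisfies (S). A suitable projectivity exchanges $0$ and
$\infty$.

The point rows and the line pencils of a compact connected generalized $n$-gon,
$n\geq3$, are abstract lines for the same reasons. Here the addition admits
division on one side only, and $\gamma$ is an arc in a punctured pencil or point
row of the other type; see \cite[\S1.8 and \S2.4]{K0}.
\end{Num}

\begin{Num}\label{infinity}{\bf The operations at infinity.}
Let $K$ be a scaled loop. Put $x+\infty=\infty-x=\infty$ for $x\in K$. For
$1\le r<\infty$ and $x\in K$, let $r\cdot x$ be the unique $y$ with
$r^{-1}\cdot y=x$. Finally, put $r\cdot\infty=\infty$, and $\infty\cdot x=\infty$
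for $x\ne0$. We claim that addition and subtraction are continuous as maps
$K\times K^+\to K^+$, and that
\[
\big([1,\infty]\times K^+\big)\setminus\{(\infty,0)\}\longrightarrow K^+,
\qquad(r,x)\mapsto r\cdot x
\]
is continuous.

Each of these functions is continuous on the preimage of $K$, which is open. So
it suffices to see that the preimage of a compact set $C\subseteq K$ is closed.
For addition and subtraction, the part of this preimage over a compact set of
values of $x$ is compact by (A). For the last function, the preimage is the
intersection of the domain with the compact set
$\{(r,r^{-1}\cdot c)\mid 1\le r\le\infty,\ c\in C\}$.
\end{Num}

\begin{Lem}\label{lem:lec}
An abstract line $L$ is locally equiconnected, and hence locally contractible.
\end{Lem}

\begin{proof}
On $K$ put $\lambda(x,y,s)=x+(1-s)\cdot(y-x)$. This is a path from $y$ to $x$,
and it is constant if $x=y$. There is a similar map $\lambda'$ on
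$L\setminus0\cong K$. Choose $\alpha,\beta\colon L\to[0,1]$ with supports in $K$
and in $L\setminus0$, respectively, such that $\max(\alpha,\beta)=1$. Agree that
$\lambda(x,y,0)=\lambda'(x,y,0)=y$ for all $x,y\in L$. For $(x,y)$ in a small
neighborhood of the diagonal,
\[
s\mapsto\lambda'\big(x,\lambda(x,y,s\alpha(x)),s\beta(x)\big)
\]
is then defined and depends continuously on $(x,y)$. It is a path from $y$ to
$x$, and it is constant if $x=y$.
\end{proof}

For lines of finite dimension, the next result is part of L\"owen's theorem. To
avoid this hypothesis we use a version of Atiyah's rotation trick \cite{At}.

\begin{Prop}\label{prop:homology}
Let $L$ be an abstract line. If $L$ is acyclic, then $K\setminus0$ is acyclic
and $L$ is weakly contractible. Otherwise there are an integer $m\ge1$ and a
based map $\varphi\colon S^m\to L$ which induces isomorphisms in homology and in
\v Cech cohomology.
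\end{Prop}

\begin{proof}
Since $K$ and $L\setminus0$ are contractible, excision gives
\[
\tilde H_q(L)\cong H_q(K,K\setminus0)\cong\tilde H_{q-1}(K\setminus0)
\]
with any coefficients. The space $L$ is path connected. If $H_1(L)=0$, then
$K\setminus0$ is path connected, and $L$ is simply connected by van Kampen's
theorem. The first assertion follows from the Hurewicz theorem.

Consider the three homotopies which send $(x,y)\in K^2$ to
\[
(x,\;y-s\cdot x),\qquad
\big(x+s\cdot(y-x),\;y-x\big),\qquad
\big(y,\;(1-s)\cdot y-x\big),
\]
where $0\le s\le1$. Each takes the value $(0,0)$ only at $x=y=0$. Performed in
succession, they show that the identity of the pair $(K^2,K^2\setminus0)$ is
homotopic to $(x,y)\mapsto(y,\iota x)$, where $\iota x=0-x$. Let $a,b$ be
homogeneous elements of $H_*(K,K\setminus0;F)$, where $F$ is a field. By the
K\"unneth theorem, $a\otimes b=\pm\,b\otimes\iota_*a$. Hence $a$ and $b$ are
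linearly dependent. So $\tilde H_*(L;F)$ has total dimension at most $1$, for
every field $F$.

The \v Cech cohomology groups of a compact metrizable space are countable. By
Lemma \ref{lem:lec}, the integral singular cohomology groups of $L$ are
therefore countable, and this forces each $H_q(L)$ to be finitely generated
\cite[Prop.~3F.12]{Ha}. A nontrivial finite cyclic summand would contribute $2$
to the dimension of $\tilde H_*(L;\ZZ/p)$ for some prime $p$. So if $L$ is not
acyclic, then $\tilde H_*(L)$ is a single copy of $\ZZ$, in some degree $m\ge1$.
For $m\ge2$ the space $L$ is simply connected. In every case the Hurewicz theorem
gives a based map $\varphi\colon S^m\to L$ representing a generator.
\end{proof}

The following theorem will be proved in Sections 2--4.

\begin{Thm}\label{thm:line}
An abstract line which is not acyclic has finite covering dimension.
\end{Thm}

\begin{proof}[Proof of Theorem A, assuming Theorem \ref{thm:line}]
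Let $L=K^+$ be a line of the plane. The complements of the three sides of a
triangle form an open cover of $P$. Each of them is homeomorphic to $K\times K$.
Their pairwise intersections are homeomorphic to $K\times(K\setminus0)$, and
their common intersection to $(K\setminus0)\times(K\setminus0)$.

If $L$ is acyclic, then all these spaces are acyclic by Proposition
\ref{prop:homology}. Then $P$ is acyclic by the Mayer--Vietoris sequence and
simply connected by van Kampen's theorem, so $P$ is weakly contractible. If $L$
is not acyclic, then $K\times K$ has finite dimension, and so has $P$. The value
of the dimension is given by L\"owen's theorem.
\end{proof}

\begin{Cor}\label{cor:polygon}
Suppose that neither the point rows nor the line pencils of a compact connected
generalized $n$-gon, $n\ge3$, are acyclic. Then the point space has finite
dimension, and $n=3,4$ or $6$.
\end{Cor}

\begin{proof}
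The point space is locally a finite product of punctured point rows and pencils
\cite[\S1.7 and Ch.~2]{K0}, so Theorem \ref{thm:line} shows that its dimension is
finite. For compact connected polygons of finite dimension, the restriction on
$n$ is the theorem of Knarr \cite{Kn} and Kramer \cite[Ch.~3]{K0}.
\end{proof}

\section{Maps of degree one and iterated loop spaces}

In this section we suppose that the sphere is a homotopy retract of $K^+$. We
use the retraction in the way a Thom class of the diagonal is used in the proof
of duality for a framed manifold. It allows us to replace a point of $K$ by a
nearby point in the image of the sphere, at the cost of $n$ suspensions.

\begin{Prop}\label{prop:PT}
Let $K$ be a scaled loop, and let $\varphi\colon S^n\to K^+$ and
$\psi\colon K^+\to S^n$ be based maps such that $\psi\varphi$ has degree $1$.
Let $A\subseteq K$ be compact, and let $Y$ be a $2n$-connected CW complex with
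base point $y_0$. Then every map $g\colon A\to\Omega^nY$ is null-homotopic.
\end{Prop}

\begin{proof}
By \ref{conv} we may assume that $g$ is defined on an open neighborhood $U$ of
$A$ in $K$. We must show that
\[
\Gamma\colon A\times S^n\to Y,\qquad\Gamma(x,w)=g(x)(w),
\]
is homotopic to the constant map, relative to $A\times\{\infty\}$.

After composing $\psi$ with a map of degree $1$ which collapses a neighborhood of
$\infty\in S^n$, we may assume that $\psi=\infty$ outside a compact set
$C\subseteq K$. Choose $r<\infty$ so large that the compact set
$C'=r^{-1}\cdot C$ satisfies
\begin{equation}\label{eq:small}
x+s\cdot a\in U\qquad\text{for all }x\in A,\ a\in C',\ s\in[0,1].
\end{equation}
By \ref{infinity} we have a map
\[
h\colon A\times S^n\to S^n,\qquad h(x,w)=\psi\big(r\cdot(\varphi(w)-x)\big).
\]
If we contract $x$ to $0$ in $K$ and let $r$ decrease to $1$, then $h$ is
deformed into $(x,w)\mapsto\psi\varphi(w)$. This map is in turn homotopic to the
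projection $(x,w)\mapsto w$. Throughout these homotopies $A\times\{\infty\}$ is
mapped to $\infty$. Hence $\Gamma$ is homotopic, relative to $A\times\{\infty\}$,
to
\[
\Gamma_0(x,w)=g(x)\big(h(x,w)\big).
\]

The space $A\times S^n$ is covered by the two closed sets
\[
B=\{(x,w)\mid\varphi(w)-x\in C'\}\qquad\text{and}\qquad B'=h^{-1}(\infty).
\]
For $0\le s\le1$ we put $\Gamma_s=y_0$ on $B'$, and
\[
\Gamma_s(x,w)=g\big(x+s\cdot(\varphi(w)-x)\big)\big(h(x,w)\big)\qquad\text{on }B.
\]
This makes sense by \eqref{eq:small}, and the two definitions agree on
$B\cap B'$. We obtain a homotopy relative to $A\times\{\infty\}\subseteq B'$,
which starts at $\Gamma_0$. At its end we have
$\Gamma_1(x,w)=g(\varphi(w))(h(x,w))$ on $B$.

The projection of $B$ to $S^n$ is a compact subset of the open set
$\varphi^{-1}(U)$. Choose a compact polyhedron $D$ between these two sets, and let
$Z=(D\times S^n)/(D\times\{\infty\})$. Then $\Gamma_1$ is the composite of two maps
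\[
A\times S^n\longrightarrow Z\longrightarrow Y.
\]
The first sends $(x,w)\in B$ to $(w,h(x,w))$ and $B'$ to the base point. The
second is $(w,z)\mapsto g(\varphi(w))(z)$. Since $Z$ is a finite complex of
dimension at most $2n$ and $Y$ is $2n$-connected, the second map is null-homotopic
as a based map.
\end{proof}

\section{From loop spaces to spheres}

Covering dimension is detected by maps to spheres, so we have to remove the loop
coordinates from Proposition \ref{prop:PT}. This is possible because, at each
prime, a sphere is built in finitely many steps from $n$-fold loop spaces of
larger spheres.

\begin{Num}\label{toda}{\bf The fibrations of James and Toda.}
Let $p$ be a prime, let $k\ge1$, and let $J=J_{p-1}S^{2k}$ be the $(p-1)$-st stage
of the James construction on $S^{2k}$. After localization at $p$ there are
homotopy fiber sequences
\[
J\to\Omega S^{2k+1}\to\Omega S^{2pk+1}
\qquad\text{and}\qquad
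S^{2k-1}\to\Omega J\to\Omega S^{2pk-1};
\]
see \cite{Ja}, \cite{To}, or \cite[Ch.~1, \S5]{Ra}. For $p=2$ we have $J=S^{2k}$,
and these are the usual EHP sequences. Continuing them to the left, we obtain for
every $j\ge0$ the $p$-local homotopy fiber sequences
\begin{gather}
\Omega^{j+3}S^{2pk+1}\to\Omega^{j+1}J\to\Omega^{j+2}S^{2k+1},\label{eq:james}\\
\Omega^{j+2}S^{2pk-1}\to\Omega^{j}S^{2k-1}\to\Omega^{j+1}J.\label{eq:toda}
\end{gather}
\end{Num}

\begin{Prop}\label{prop:desuspend}
Let $A$ be a compact metrizable space and let $n\ge2$. Suppose that every map
$A\to\Omega^nY$ is null-homotopic whenever $Y$ is a $2n$-connected CW complex.
Then every map $f\colon A\to S^N$ is null-homotopic, for every odd $N>n$.
\end{Prop}

\begin{proof}
Call a path connected space $Z$ \emph{good} if every map $A\to Z$ is
null-homotopic. If the base and the fiber of a homotopy fiber sequence are good,
then so is the total space, by the homotopy lifting property.

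Fix a prime $p$. We claim that $\Omega^jS^M_{(p)}$ is good whenever $M$ is odd,
$j\ge0$ and $M-j>n$. For $j\ge n$ this follows from the hypothesis, because
$\Omega^{j-n}S^M_{(p)}$ is $2n$-connected. For $j<n$ we use downward induction on
$j$. Write $M=2k-1$. The induction hypothesis applies to the $p$-localizations of
\[
\Omega^{j+2}S^{2k+1},\qquad\Omega^{j+3}S^{2pk+1},\qquad\Omega^{j+2}S^{2pk-1},
\]
since in each case the dimension of the sphere exceeds the number of loops by at
least $M-j$. So $\Omega^{j+1}J_{(p)}$ is good by \eqref{eq:james}, and then
$\Omega^jS^M_{(p)}$ is good by \eqref{eq:toda}. This proves the claim. In
particular, $S^N_{(p)}$ is good for every $p$.

Embed $A$ in the Hilbert cube, and write it as the intersection of compact
neighborhoods $A_1\supseteq A_2\supseteq\cdots$, each of which is the product of a
compact polyhedron and a Hilbert cube. We may assume that $f$ is defined on $A_1$;
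let $f_i$ be its restriction to $A_i$. A null-homotopy of $A\to S^N_{(p)}$ lies in
a finite subcomplex, which is an ANR, so it extends over a neighborhood of $A$.
Thus for each $p$ there is an $i(p)$ such that $f_i$ becomes null-homotopic in
$S^N_{(p)}$ for all $i\ge i(p)$.

The space $S^N_{(2)}$ is a mapping telescope of self-maps of $S^N$ of odd degree.
By compactness, the composite of $f_{i(2)}$ with a self-map of some odd degree $q$
is null-homotopic. This self-map is a $p$-local equivalence if $p$ does not divide
$q$, so we may take $i(p)=i(2)$ for all these primes. Only finitely many primes
remain. Hence there is a single $i$ such that $f_i$ becomes null-homotopic in
$S^N_{(p)}$ for every $p$. For a finite complex $X$ and $N\geq2$, the map
\[
[X,S^N]\longrightarrow\prod_p\,[X,S^N_{(p)}]
\]
is injective \cite[Thm.~II.5.3]{HMR}. So $f_i$ is null-homotopic, and hence so is
$f$.
\end{proof}

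\begin{Cor}\label{cor:dim}
Let $K$ be a scaled loop and let $n\ge2$. If there are based maps
$S^n\to K^+\to S^n$ whose composite has degree $1$, then $K$ has finite covering
dimension.
\end{Cor}

\begin{proof}
Let $N>n$ be odd, and let $A\subseteq X$ be compact subsets of $K$. By
Propositions \ref{prop:PT} and \ref{prop:desuspend}, every map $A\to S^N$ is
null-homotopic. By Borsuk's homotopy extension theorem it extends over $X$. This
extension property means that $\dim X\le N$ \cite[Thms.~VI.4 and VI.5]{HW}. Since
$K$ is a countable union of compact sets, $\dim K\le N$.
\end{proof}

\section{The degrees of stable maps from a line to a sphere}

Let $L$ be an abstract line which is not acyclic, and let $\varphi\colon S^m\to L$
be as in Proposition \ref{prop:homology}. For $k\ge0$ put
\[
K_k=(L\setminus\{\infty\})\times\RR^k,\qquad
\varphi_k=\varphi\wedge\id\colon S^{m+k}\to L\wedge S^k=K_k^+.
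\]
Then $K_k$ is a scaled loop, and $\varphi_k$ induces an isomorphism in \v Cech
cohomology. By the \emph{degree} of a based map $\psi\colon K_k^+\to S^{m+k}$ we
mean the degree of $\psi\varphi_k$. By Corollary \ref{cor:dim}, applied to $K_k$,
Theorem \ref{thm:line} is a consequence of the next statement.

\begin{Prop}\label{prop:degree}
For all large $k$ there is a based map $K_k^+\to S^{m+k}$ of degree $1$.
\end{Prop}

The proof combines an equivariant $p$-th power with the splitting of equivariant
stable cohomotopy. Operations of this kind go back to Segal \cite{Se}. The idea of
lowering a $p$-adic valuation by an operation modeled on $d\mapsto(d^p-d)/p$ is
familiar from the theory of $\delta$-rings, and is used in stable homotopy theory
by Carmeli, Schlank and Yanovski \cite{CSY}. Such operations naturally act in
cohomological degree $0$. Here the translations of $K_k$ provide one in degree $m$.

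\begin{Num}\label{splitting}{\bf The Segal--tom Dieck splitting.}
Let $G=\ZZ/p$, with $p$ prime. The fixed point spectrum of the $G$-equivariant
sphere spectrum splits as
\[
(\Sph_G)^G\simeq\Sph\vee\Sigma^\infty BG_+;
\]
see \cite{tD} and \cite[Ch.~V]{LMS}. Its group $\pi_0$ is the Burnside ring of $G$,
and the two summands contribute the subgroups generated by the $G$-sets $G/G$ and
$G$, respectively. A based $G$-self-map of a representation sphere which has degree
$d_1$, and degree $d_G$ on the fixed set, represents the element
\[
d_G\,[G/G]+\frac{d_1-d_G}{p}\,[G].
\]
Projecting to the second summand and collapsing $BG$ to a point, we get a map of
spectra $\theta\colon(\Sph_G)^G\to\Sph$ which sends this element to $(d_1-d_G)/p$.
\end{Num}

\begin{Lem}\label{lem:theta}
Let $X$ be a compact based space with trivial $G$-action, and let $V$ be an
orthogonal representation of $G$ with $V^G=0$. Let
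$F\colon X\wedge V^+\to S^n\wedge V^+$ be a based $G$-map, with restriction
$F^G\colon X\to S^n$ to the fixed sets, and let $\sigma\colon S^n\to X$ be a based
map. Put $d_1=\deg\big(F(\sigma\wedge\id)\big)$ and $d_G=\deg(F^G\sigma)$. Then for
some $l$ there is a based map $\psi'\colon X\wedge S^l\to S^{n+l}$ such that
$\psi'(\sigma\wedge\id)$ has degree $(d_1-d_G)/p$.
\end{Lem}

\begin{proof}
Let $M$ be the space of based $G$-maps $V^+\to S^n\wedge V^+$. Regard the target as
the unit sphere of $W=\RR\oplus\RR^n\oplus V$. Radial projection shows that $M$ is a
retract of an open subset of a closed affine subspace of the Banach space of
$G$-maps $V^+\to W$. So $M$ is an ANR and has the based homotopy type of a CW
complex. By \ref{conv}, the adjoint $X\to M$ of $F$ factors up to based homotopy
through a finite complex. We may therefore assume that $X$ is a finite complex.

Since $G$ acts trivially on $X$, the map $F$ defines a map of spectra
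$\Sigma^\infty X\to\Sigma^n(\Sph_G)^G$. Its composite with $\Sigma^n\theta$ is
represented by a map $\psi'$ on some suspension of $X$. By naturality and
\ref{splitting}, the composite of $\psi'$ with $\sigma\wedge\id$ has the stated degree.
\end{proof}

For the rest of this section we fix $k\ge3$ and write $K=K_k$ and $n=m+k$. The group
$G$ acts on $K^p$ and on $(\RR^n)^p$ by cyclic permutation of the factors. Let
$\Delta\subseteq K^p$ be the diagonal. We split $(\RR^n)^p=\RR^n\oplus V$ into the
diagonal and its orthogonal complement. Then $\dim V=n(p-1)$, and $G$ acts freely on
the unit sphere $S(V)$. The next lemma provides a substitute for an equivariant
tubular neighborhood of $\Delta$.

\begin{Lem}\label{lem:tube}
There is a based $G$-map $E\colon K^+\wedge V^+\to(K^p)^+$ whose restriction
$K^+\to\Delta^+=K^+$ to the fixed sets is based homotopic to the identity.
\end{Lem}

\begin{proof}
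The map $(x_1,\dots,x_p)\mapsto(x_1,x_2-x_1,\dots,x_p-x_1)$ is a homeomorphism
\[
K^p\setminus\Delta\;\cong\;K\times(K^{p-1}\setminus0).
\]
By the proof of Proposition \ref{prop:homology} and the K\"unneth theorem,
$K^{p-1}\setminus0$ has the homology of a sphere of dimension $n(p-1)-1$. It is also
simply connected. Indeed, $K^{p-1}=K'\times\RR^3$ with $K'$ contractible, and a small
change of the last three coordinates moves any loop in $K^{p-1}\setminus0$ into the
simply connected subset $K'\times(\RR^3\setminus0)$. Hence $K^p\setminus\Delta$ is
$(n(p-1)-2)$-connected. Now $S(V)$ is a free $G$-CW complex of dimension $n(p-1)-1$.
Extending over one orbit of cells at a time, we obtain a $G$-map
\[
f=(f_1,\dots,f_p)\colon S(V)\to K^p\setminus\Delta.
\]

Let $D(V)$ be the unit disk. We define a $G$-map $\Lambda\colon K\times D(V)\to K^p$ by
\[
\Lambda(x,tv)=\big(x+t\cdot f_1(v),\dots,x+t\cdot f_p(v)\big),
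\qquad v\in S(V),\quad0\le t\le1.
\]
Then $\Lambda(x,0)=(x,\dots,x)$. For $t>0$ the point $\Lambda(x,tv)$ is not in
$\Delta$, because $a\mapsto x+t\cdot a$ is injective. In particular, $\Lambda$ takes
the value $0$ only at $(0,0)$.

Choose a $G$-invariant map $\rho\colon(K\times V)^+\to[1,\infty]$ with $\rho(0,0)=1$,
which equals $\infty$ outside a compact subset of $K\times\operatorname{int}D(V)$.
Using \ref{infinity} for the scaled loop $K^p$, put
\[
E(z)=\rho(z)\cdot\Lambda(z)\quad\text{for }z\in K\times D(V),
\qquad E(z)=\infty\quad\text{otherwise}.
\]
The pair $(\rho(z),\Lambda(z))$ is never $(\infty,0)$, and $E=\infty$ outside a
compact subset of $K\times\operatorname{int}D(V)$. So $E$ is a continuous based
$G$-map. On the fixed sets it is $x\mapsto\rho_0(x)\cdot x$, where $\rho_0$ is the
restriction of $\rho$ to $K^+$. The maps $x\mapsto\rho_s(x)\cdot x$ with
$1/\rho_s=s+(1-s)/\rho_0$ form a based homotopy to the identity.
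\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:degree}]
The degree is unchanged by suspension, and it is a homomorphism from the stable
cohomotopy group $\varinjlim_k\,[L\wedge S^k,S^{m+k}]$ to $\ZZ$. Let $d\ZZ$ be its
image, with $d\ge0$. We have to show that $d=1$.

A generator of $\cH^m(L)$ is pulled back from a class on a finite complex. By Serre's
theorem \cite{Ser}, rational stable cohomotopy and rational cohomology agree on finite
complexes. So a nonzero multiple of this class is induced by a stable map to $S^m$.
Therefore $d\ne0$.

Suppose that a prime $p$ divides $d$. Choose $k\ge3$ and a based map
$\psi\colon K^+\to S^n$ of degree $d$, where $K=K_k$ and $n=m+k$ as above. Consider
the $G$-map
\[
F\colon K^+\wedge V^+\xrightarrow{\;E\;}(K^p)^+=(K^+)^{\wedge p}
\xrightarrow{\;\psi^{\wedge p}\;}(S^n)^{\wedge p}=S^n\wedge V^+ .
\]
We apply Lemma \ref{lem:theta} to $F$ and $\sigma=\varphi_k$. By Lemma
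\ref{lem:tube}, the map $F^G$ is homotopic to $\psi$, so $d_G=d$. Since $\varphi_k^*$
is an isomorphism, $\psi$ pulls a generator of $\cH^n(S^n)$ back to $du$, where $u$
generates $\cH^n(K^+)$. Hence $\psi^{\wedge p}$ pulls a generator back to
$d^p\,u\times\dots\times u$. It follows that $d_1=ed^p$ for some integer $e$.

The lemma now yields a stable map of degree $(ed^p-d)/p$. This number must lie in
$d\ZZ$, so $p$ divides $ed^{p-1}-1$. That is impossible, since $p$ divides $d$. Hence
$d=1$.
\end{proof}

This completes the proof of Theorem \ref{thm:line}, and of Theorem A.

\section{Acyclic lines}

The corollaries rest on two further properties of abstract lines.

\begin{Lem}\label{lem:fpf}
Every abstract line $L$ has a self-map without fixed points.
\end{Lem}

\begin{proof}
Let $c_s$ be a contraction of $L\setminus0$, with $c_0=\id$ and $c_1=\infty$. Choose
$\tau\colon K\to[0,1]$ with compact support and equal to $1$ near $0$. For
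$x\in K\setminus0$ put
\[
T(x)=x+c_{\tau(x)}(0-x).
\]
Then $T(x)\ne x$, because the second summand is not $0$. We have $T=\infty$ near $0$
and $T=0$ near $\infty$. So $T$ extends to a self-map of $L$ without fixed points.
\end{proof}

\begin{Lem}\label{lem:cd}
If the abstract line $L=K^+$ is acyclic, then $K$ has infinite cohomological dimension
with respect to every abelian group $R\ne0$.
\end{Lem}

\begin{proof}
We use coefficients in $R$. By hypothesis $H^*_c(K)=0$, and so
$H^1_c(K\setminus0)\cong R$. If the cohomological dimension is finite, there is
therefore a largest $q$ such that $H^q_c(U)\ne0$ for some open set $U\subseteq K$. By
the Mayer--Vietoris sequence and the maximality of $q$, the group $H^q_c(U)$ is generated
by the images of the groups $H^q_c(U')$, where $U'$ runs through any open cover of $U$.
We obtain a contradiction if every $x\in U$ has an open neighborhood $U'\subseteq U$ for
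which $H^q_c(U')\to H^q_c(U)$ is zero.

After a translation we may assume that $x=0$. Choose a relatively compact open
neighborhood $U'$ of $0$ such that the compact set $C=[0,1]\cdot\overline{U'}$ lies in
$U$. Choose $\rho\colon U^+\to[1,\infty]$ equal to $1$ on $C$ and to $\infty$ near the
base point. Then $y\mapsto\rho(y)\cdot y$ is a based map $U^+\to K^+$. It is the identity
on $U'$. It sends no other point into $U'$, because $\rho(y)\cdot y\in U'$ implies
$y\in C$. So the collapse map $U^+\to(U')^+$ factors through $K^+$, and
$H^q_c(U')\to H^q_c(U)$ factors through $H^q_c(K)=0$.
\end{proof}

\begin{proof}[Proof of Corollary B]
By L\"owen's theorem, (a) implies the other three conditions. By Theorem A, (d) implies
(a). Let $L=K^+$ be a line. By the proof of Theorem A, it remains to show that each of
(b) and (c) prevents $L$ from being acyclic.

For (b) this follows from Lemma \ref{lem:cd}, since $K$ is locally closed in $P$. If $P$
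is an ANR, then so are its open subset $K\times K$ and the retract $K$ of this subset.
Then $L$ is the union of two open ANRs, and hence a compact ANR. By Lemma \ref{lem:fpf}
and the Lefschetz fixed point theorem, $L$ is not acyclic.
\end{proof}

\begin{proof}[Proof of Corollary C]
Suppose that the dimension is infinite. Then $L$ and $P$ are weakly contractible. So is
the flag space, which is a locally trivial bundle over $P$ with fiber $L$
\cite[51.23]{CPP}. All three spaces are compact and locally contractible. Hence they have
the mod $p$ \v Cech cohomology of a point, for every prime $p$. By Smith's theorem, which
holds for compact spaces of any dimension \cite[Ch.~III, \S7]{Br}, the fixed set of an
action of $\ZZ/p$ on any of them is nonempty and connected.

A nontrivial homology of finite order has a power of prime order. This power is continuous,
as central collineations can be expressed by joining and intersecting. Its fixed set in
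$P$ is the disjoint union of the axis and the center, which is disconnected. A continuous
polarity $\pi$ without absolute points defines the free involution
$(x,\ell)\mapsto(\ell^\pi,x^\pi)$ of the flag space. Finally, if the addition of $K$ is
commutative, then $x\mapsto0-x$ is an involution of $L=K^+$. Under the stated hypothesis
its fixed set is $\{0,\infty\}$. In each case we have a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary D]
By Lemmas \ref{lem:lec} and \ref{lem:fpf}, statement (F) implies that no abstract line is
acyclic. The assertions now follow from Corollary \ref{cor:polygon} and L\"owen's theorem.
\end{proof}

\end{document}
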